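# Cut-and-project sets with convex or semialgebraic windows are bi-Lipschitz to lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Burago and Kleiner asked whether cut-and-project sets are bi-Lipschitz equivalent to lattices. We prove that they are, in every dimension and codimension and for every slope, when the window is convex, semialgebraic, or bounded by a real-analytic hypersurface. For all slopes this was previously known only for planes in $\mathbb R^3$. We also show that the statement is false for windows with $C^\infty$ boundary.

## 1. Introduction

Let $p,q$ be the projections of $\mathbb R^d\times\mathbb R^m$ onto its two factors. A lattice $\Gamma\subset\mathbb R^{d+m}$, a point $z$ and a bounded Borel *window* $W\subset\mathbb R^m$ define the *cut-and-project set*
$$Y=\{p(\xi):\ \xi\in z+\Gamma,\ q(\xi)\in W\}.$$
This set is uniformly discrete. It is relatively dense, hence a Delone set, if for example $q(\Gamma)$ is dense and $W$ has nonempty interior. A Delone set is *rectifiable* if it admits a bi-Lipschitz bijection onto $\mathbb Z^d$.

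Non-rectifiable Delone sets were found by Burago–Kleiner [BK1] and McMullen [Mc]. Burago and Kleiner then asked whether cut-and-project sets are rectifiable [BK2, Problem 3]; see also [A, Problem 2.8.2] and [SS, Open Problem 7.2].

**Previous results.**

* Burago and Kleiner [BK2] proved rectifiability for $(d,m)=(2,1)$, interval windows and Diophantine slopes.
* Haynes, Kelly and Weiss [HKW] proved it for all $(d,m)$ under a Diophantine condition, when $\partial W$ has upper Minkowski dimension less than $m$. Koivusalo and Lagacé [KL] refined this. Both papers use the summable-discrepancy criterion of [BK2, ACG], which can fail for Liouville slopes.
* Haynes [H2] recently removed the Diophantine condition for $(d,m)=(2,1)$ and finite unions of intervals, using continued fractions.
* Haynes [H1] also found a non-rectifiable example with $(d,m)=(2,1)$. The boundary of its window is countable, with upper Minkowski dimension $1=m$.

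So some hypothesis on the window is needed. For standard windows such as balls and polytopes, the problem remained open beyond planes in $\mathbb R^3$. We settle it.

**Theorem A.** *Let $d,m\ge1$, and let $\Gamma$ and $z$ be arbitrary. Suppose that the window $W$ is a finite Boolean combination of convex Borel sets and sets definable in an o-minimal expansion of the real field. If $Y$ is relatively dense, then it is rectifiable.*

*More precisely, $Y$ has a density $\rho>0$, and for every $\eta>0$ there are a homeomorphism $\Phi$ of $\mathbb R^d$ and a bijection $F:Y\to\rho^{-1/d}\mathbb Z^d$ with*
$$\operatorname{Lip}(\Phi-\mathrm{id})\le\eta,\qquad \sup_{y\in Y}|F(y)-\Phi(y)|<\infty .$$

This covers all convex bodies, all polytopes, all bounded semialgebraic sets, and all compact domains with real-analytic boundary. Analytic cannot be weakened to smooth.

**Theorem B.** *For all $d\ge2$ and $m\ge2$ there is a non-rectifiable cut-and-project Delone set for which $p|_\Gamma$ is injective, $q(\Gamma)$ is dense, and $W$ is a $C^\infty$ domain diffeomorphic to a closed ball.*

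In particular, the Diophantine hypothesis of [HKW] cannot be dropped for the class of windows considered there.

**Method.** We start from an idea that Adiceam, Solomon and Weiss used for dense forests [ASW, §§5–7]. A long orbit segment in a torus that is not $\varepsilon$-dense must be following a rational subtorus, and linear algebra limits how many such resonances can occur together. They use this to choose, among several lattices, one without resonance.

We have only one lattice, so we keep the rational subtorus and use it as a model of $Y$. At a fixed accuracy $\varepsilon$, a dimension count shows that the model changes at most $d+m$ times as the scale grows. Apart from $O(\log(1/\varepsilon))$ dyadic scales, the model density is a superposition of indicator functions of affine slices of $W$.

These densities have jumps that persist over arbitrarily many scales. The main new ingredients are a *linear* criterion for rectifiability (§3) and an estimate for such jumps that is independent of the number of scales (§4). The criterion combines Moser's flow [Mo] with the scale-by-scale composition of [RY, Mc, BK2]. Treating a long range of scales in one step is also central to [H2].

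**Notation.** Cubes are axis-parallel. For $k\ge4$, let $\mathcal D_k$ be the set of half-open dyadic cubes of side $2^k$; no smaller dyadic cubes are used. A dyadic cube $Q$ has centre $c_Q$, side $\ell(Q)$ and parent $\hat Q$. We write $\lambda Q$ for the closed concentric cube of side $\lambda\ell(Q)$, and $h_Q$ for the mean of $h$ on $Q$. For a signed measure or density $\nu$, put
$$\mathbb E_k\nu=\sum_{Q\in\mathcal D_k}\frac{\nu(Q)}{|Q|}\,1_Q .$$

## 2. Tame windows

An *$M$-wall* is the zero set of an $M$-Lipschitz function $H:\mathbb R^d\to\mathbb R$ satisfying $H(x+te)=H(x)+t$ for some unit vector $e$ and all $x,t$. In other words, it is a Lipschitz graph. A set is *$M$-thin* if it is covered by at most $M$ such walls.

A Borel set $W\subset\mathbb R^m$ is *tame* if there is $M\ge 1$ such that:

* **(T1)** for every affine $A:\mathbb R\to\mathbb R^m$, the set $\partial(A^{-1}W)$ has at most $M$ points;
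* **(T2)** for every affine $A:\mathbb R^d\to\mathbb R^m$ and every cube $Q$, the set $Q\cap\partial(A^{-1}W)$ is $M$-thin.

We prove Theorem A for all bounded tame windows. This suffices by the following lemma.

**Lemma 1.** *Tame sets form a translation-invariant Boolean algebra containing all convex Borel sets and all definable sets.*

*Proof.* Translation invariance is clear. The boundary of a Boolean combination lies in the union of the boundaries, so tame sets form an algebra.

Let $W$ be convex. Then (T1) is clear. For (T2), let $E=A^{-1}W$, which we may assume nonempty. Each point of $\partial E$ has an outer unit normal $n$, and $n\cdot e\ge d^{-1/2}$ for one of the $2d$ vectors $e=\pm e_i$. For each $e$ that occurs, put
$$H_e(x)=\sup_n\frac{n\cdot x-\sup_{y\in E}n\cdot y}{n\cdot e},$$
where $n$ ranges over unit vectors with $n\cdot e\ge d^{-1/2}$ and $\sup_{y\in E}n\cdot y<\infty$. The functions $H_e$ define $\sqrt d$-walls covering $\partial E$.

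Let $W$ be definable. Then (T1) is the uniform finiteness property of o-minimal structures. For (T2) we may rescale so that $Q=[0,1]^d$. The sets $Q\cap\partial(A^{-1}W)$ form a definable family of sets with empty interior.

We use L-regular decomposition with parameters [KP, §1]. It says that each member of a definable family is a union of boundedly many cells of the following kind. In suitable orthogonal coordinates, the cell is built by adding one coordinate at a time, either as a graph or as a band over the preceding cell, and all the functions involved are Lipschitz with a uniform constant.

A cell with empty interior has a graph step $x_i=h(x_1,\dots,x_{i-1})$. Extending $h$ to a Lipschitz function on $\mathbb R^{i-1}$ places the cell in a wall with a uniform constant. ∎

## 3. A linear criterion for rectifiability

In this section, constants $C$ depend only on $d$. Fix an even smooth probability density $\psi_1$ supported in $[-1,1]$, and let $\psi(x)=\prod_i\psi_1(x_i)$. For a smooth vector field $v$ and an integer $k\ge0$, put
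$$\|v\|_{k,x}=\max_{0\le i\le2}\ \sup_{|y-x|\le2^k}2^{k(i-1)}|D^iv(y)|.$$

Let $w:\mathbb R^d\to[0,\infty)$. A function $g$ *has cost at most $w$* if there are finitely many smooth vector fields $v_0,\dots,v_n$ with
$$g=\sum_k\operatorname{div}v_k,\qquad \sum_k\|v_k\|_{k,x}\le w(x)\quad\text{for all }x.$$
We write $h\prec w$ if $\psi*h$ has cost at most $w$. It is essential that the sum over scales is taken separately at each point $x$.

We use three properties without further mention.

1. If $h\prec w$ and $h'\prec w'$, then $sh+s'h'\prec|s|w+|s'|w'$.
2. Costs can be summed over infinitely many functions when the functions and their cost bounds are supported in a locally finite family of cubes of equal size. Indeed, the fields are supported in those cubes and vanish once $2^k$ exceeds the side length.
3. Suppose $h_\omega\prec w$ for a bounded measurable family in a finite-dimensional space, and $\sigma$ is a finite signed measure. Then $\int h_\omega\,d\sigma\prec\|\sigma\|w$. Indeed, $\{h:h\prec w\}$ is symmetric and convex, and in finite dimensions the mean of a bounded random vector with values in a convex set lies in that set.

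**Proposition 2.** *There is $\eta_0(d)>0$ with the following property. If $h\prec\eta$ for a constant $\eta\le\eta_0$, then there is a diffeomorphism $\Phi$ of $\mathbb R^d$ with*
$$\det D\Phi=1+\psi*h,\qquad \|D\Phi-I\|\le C\eta\le\tfrac12 .$$

*Proof.* Let $v_0,\dots,v_n$ represent $\psi*h$. For $0\le t\le1$ put
$$g_k=1+\sum_{l\ge k}\operatorname{div}v_l,\qquad g_{k,t}=g_k-t\operatorname{div}v_k,\qquad u_{k,t}=v_k/g_{k,t}.$$
For small $\eta_0$ we have $g_{k,t}\ge1/2$ and $|\nabla g_{k,t}|\le C\eta2^{-k}$. Hence $|u_{k,t}|\le2^{k+1}\eta$ everywhere, and
$$|Du_{k,t}(y)|\le C\|v_k\|_{k,x}\qquad\text{whenever }|y-x|\le2^k.\tag{1}$$

Let $\Phi_k$ be the time-one flow of $u_{k,t}$. Since $\partial_tg_{k,t}+\operatorname{div}(g_{k,t}u_{k,t})=0$, we have $(g_{k+1}\circ\Phi_k)\det D\Phi_k=g_k$. As $g_{n+1}=1$, the map $\Phi=\Phi_n\circ\dots\circ\Phi_0$ has Jacobian $g_0=1+\psi*h$.

Up to the end of stage $k$, the trajectory starting at $x$ moves by at most $\sum_{l\le k}2^{l+1}\eta\le2^k$. So (1) applies along this trajectory, always with the same base point $x$. Grönwall's inequality gives
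$$\|D\Phi(x)-I\|\le\exp\Big(C\sum_k\|v_k\|_{k,x}\Big)-1\le C\eta.\qquad∎$$

**Corollary 3.** *Let $Y$ be a Delone set with counting measure $\mu$, and suppose that $\mathbb E_n\mu\to\rho>0$ uniformly. Suppose that for some $a$ and some $\eta\le\eta_0$,*
$$\mathbb E_a\mu-\mathbb E_n\mu\prec\eta\rho\qquad\text{for all }n>a.$$
*Then there are a homeomorphism $\Phi$ with $\operatorname{Lip}(\Phi-\mathrm{id})\le C\eta$ and a bi-Lipschitz bijection $F:Y\to\rho^{-1/d}\mathbb Z^d$ at bounded distance from $\Phi|_Y$.*

*Proof.* Apply Proposition 2 to $(\mathbb E_a\mu-\mathbb E_n\mu)/\rho$, and translate the resulting maps so that they fix $0$. A subsequence converges locally uniformly to a map $\Phi$ with $\operatorname{Lip}(\Phi-\mathrm{id})\le C\eta\le1/2$. This map is a bi-Lipschitz homeomorphism.

The Jacobians converge uniformly to $g/\rho$, where $g=\psi*\mathbb E_a\mu$. Passing to the limit in the change of variables formula gives $\Phi_*(g\,dx)=\rho\,dx$.

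Write $g=\sum_{y\in Y}g_y$, where $g_y=\psi*1_Q/|Q|$ for the cube $Q\in\mathcal D_a$ containing $y$. For $w\in\rho^{-1/d}\mathbb Z^d$ set
$$c(y,w)=\int_{\Phi^{-1}(w+[0,\rho^{-1/d})^d)}g_y .$$
This nonnegative matrix has all row and column sums equal to $1$. Moreover, $|\Phi(y)-w|$ is bounded on its support. The support is therefore a locally finite bipartite graph satisfying Hall's condition on both sides, and so it contains a perfect matching $F$.

A bounded-displacement bijection between uniformly discrete sets is bi-Lipschitz. Applying this to $F\circ\Phi^{-1}$ shows that $F$ is bi-Lipschitz. ∎

## 4. The cost of a discontinuity

In this section, constants $C$ depend only on $d$ and $M$.

**Lemma 4.** *There is a smooth function $\phi$ of integral $1$, supported in $[-\frac14,\frac14]^d$, with the following properties. Put $\phi_{c,r}=r^{-d}\phi((\cdot-c)/r)$ and $\phi_Q=\phi_{c_Q,\ell(Q)}$.*

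*(a) For each dyadic cube $Q$, the function $\psi*1_Q-|Q|\phi_Q$ has cost at most $C1_{2Q}$.*

*(b) Let $\ell=2^k$, $r,r'\in[\ell,2\ell]$ and $|c-c'|\le\lambda\ell$. Then $\phi_{c,r}-\phi_{c',r'}$ has cost at most $C_\lambda\ell^{-d}1_V$, where $V$ is the $2\sqrt d\,\ell$-neighbourhood of the segment $[c,c']$.*

*Proof.* (a) Take a smooth $\chi$ equal to $0$ on $(-\infty,2]$ and to $1$ on $[3,\infty)$. Put $\kappa_0=\psi_1*\max(\cdot,0)$, and $\kappa_k(s)=s\chi(2^{-k}s)$ for $k\ge1$. For $Q=\prod_i[\alpha_i,\beta_i)\in\mathcal D_n$ define
$$g_{k,i}(s)=\kappa_k'(s-\alpha_i)+\kappa_k'(\beta_i-s)-1,\qquad b_k(x)=\prod_ig_{k,i}(x_i).$$
Then $b_0=\psi*1_Q$. For $1\le k\le n-3$, the function $g_{k,i}$ is supported in $[\alpha_i+2^{k+1},\beta_i-2^{k+1}]$. By scaling, $b_{n-3}=|Q|\phi_Q$ for a function $\phi$ independent of $Q$ and supported in $[-\frac14,\frac14]^d$.

For $0\le k\le n-4$, put $\delta_k=\kappa_k-\kappa_{k+1}$. Then $b_k-b_{k+1}=\operatorname{div}v_k$, where
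$$(v_k)_i(x)=\big(\delta_k(x_i-\alpha_i)-\delta_k(\beta_i-x_i)\big)\prod_{l<i}g_{k+1,l}(x_l)\prod_{l>i}g_{k,l}(x_l).$$
These fields are compactly supported, so $\int\phi=1$. They satisfy $\|v_k\|_{k,x}\le C1_{2Q}(x)$.

For $k\ge1$, the function $\delta_k$ is supported in $[2\cdot2^k,6\cdot2^k]$. Hence $\|v_k\|_{k,x}$ vanishes unless $2^k\le\operatorname{dist}(x,\partial Q)\le7\cdot2^k$. For a given $x$ this allows at most three values $k\ge1$, which proves (a).

(b) Interpolate linearly from $(c_0,r_0)=(c,r)$ to $(c_1,r_1)=(c',r')$, and use the single field
$$v_k(x)=\int_0^1\phi_{c_t,r_t}(x)\Big(c'-c+(r'-r)\frac{x-c_t}{r_t}\Big)dt.$$
The divergence of the integrand is $-\partial_t\phi_{c_t,r_t}$. The bounds on its derivatives and support are immediate. ∎

Fix the constants
$$L=4\sqrt d\,M+1,\qquad\Lambda=6L,\qquad K=2\Lambda.$$
A partition $\mathcal F$ of a dyadic cube $R$ into dyadic cubes is *regular* if, for $Q,Q'\in\mathcal F$, the condition $\Lambda Q\cap\Lambda Q'\ne\emptyset$ implies $\ell(Q)\le4\ell(Q')$. In that case
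$$\sum_{Q\in\mathcal F}1_{\Lambda Q}\le C1_{\Lambda R}.\tag{2}$$

**Lemma 5.** *Let $\mathcal G$ be a family of closed cubes that is closed under taking subcubes, and let $\ell(R)\ge2^a$. Starting from $R$, repeatedly subdivide each dyadic cube $Q$ unless $KQ\in\mathcal G$ or $\ell(Q)=2^a$. The resulting partition $\mathcal F_a(R,\mathcal G)$ is regular.*

*Proof.* Suppose that $\Lambda Q$ meets $\Lambda Q'$ and that the sides satisfy $\ell'\le\ell/8$. Then $KQ\in\mathcal G$ and $K\hat Q'\notin\mathcal G$. But every point of $K\hat Q'$ has sup-distance from $c_Q$ at most
$$\tfrac12\Lambda(\ell+\ell')+\tfrac12\ell'+K\ell'\le\tfrac1{16}(13\Lambda+1)\ell\le\tfrac12K\ell.$$
Thus $K\hat Q'\subset KQ$, a contradiction. ∎

The next lemma has no loss in the number of scales. Mass at scale $\ell$ is transported at distance comparable to $\ell$ from a wall, so different scales use different regions of space. Similar chains are used to solve the divergence equation on John domains [DRS].

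**Lemma 6.** *Let $\mathcal F$ be a regular partition of $R$, and let $\Sigma$ be $M$-thin. Let $h$ be constant on each cube of $\mathcal F$, with $|h|\le1$. Suppose that $K\hat Q$ meets $\Sigma$ whenever $Q\in\mathcal F\setminus\{R\}$ and $h_Q\ne0$. Then*
$$(h-h_R)1_R\prec C1_{\Lambda R}.$$

*Proof.* We may assume $\mathcal F\ne\{R\}$. Put $s_Q=h_Q|Q|$. By Lemma 4(a) and (2), it suffices to bound the cost of $\sum_Qs_Q(\phi_Q-\phi_R)$.

Assign each $Q$ with $s_Q\ne0$ to one of the walls $\{H=0\}$ covering $\Sigma$ that meets $K\hat Q$. Split further according to the sign of $H(c_Q)$. This gives at most $2M$ classes, and it suffices to treat one class $\mathcal F'$. Replacing $(H,e)$ by $(-H,-e)$ if necessary, we have
$$0\le H(c_Q)\le C\ell(Q)\qquad(Q\in\mathcal F').$$

For dyadic $P\subset R$ define
$$\phi_P^\sharp=\phi_{c_P+L\ell(P)e,\ \ell(P)},\qquad t_P=\sum_{Q\in\mathcal F',\ Q\subset P}s_Q.$$
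Then $|t_P|\le|P|$, and telescoping gives
$$\sum_{Q\in\mathcal F'}s_Q(\phi_Q-\phi_R)=\sum_{Q\in\mathcal F'}s_Q(\phi_Q-\phi_Q^\sharp)+\sum_{P\subsetneq R}t_P(\phi_P^\sharp-\phi_{\hat P}^\sharp)+t_R(\phi_R^\sharp-\phi_R).$$
By Lemma 4(b) and (2), the first and last terms have cost at most $C1_{\Lambda R}$.

Consider a middle term with $t_P\ne0$. Put $\ell=\ell(P)$ and choose $Q\in\mathcal F'$ inside $P$. By Lemma 4(b), the term has cost at most $C1_{V_P}$, where $V_P\subset\Lambda P$ and each $x\in V_P$ has the form
$$x=y+te,\qquad |y-c_Q|\le4\sqrt d\,\ell,\qquad L\ell\le t\le2L\ell.$$
Since $H(x)=H(y)+t$, the choice of $L$ gives
$$\ell\le H(x)\le C\ell\qquad(x\in V_P).$$
So a given point $x$ lies in $V_P$ for boundedly many side lengths $\ell(P)$, and for boundedly many $P$ of each side length. Hence $\sum_P1_{V_P}\le C1_{\Lambda R}$. ∎

Apply Lemma 6 to the partition of each $R\in\mathcal D_{k+1}$ into its children, with $\Sigma$ a hyperplane through $c_R$. Summing over $R$ gives
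$$|\mathbb E_k\nu|\le\varepsilon\quad\Longrightarrow\quad\mathbb E_k\nu-\mathbb E_{k+1}\nu\prec C\varepsilon.\tag{3}$$

We next treat superpositions of many discontinuities whose sum is small only because of cancellation.

**Proposition 7.** *Let $R$ be a dyadic cube with $\ell(R)\ge2^a$, and let $\sigma$ be a finite signed measure on a space $\Omega$. Let $(E_\omega)_{\omega\in\Omega}$ be a jointly measurable family of subsets of $\mathbb R^d$ such that each $KR\cap\partial E_\omega$ is $M$-thin. Put $f=\int1_{E_\omega}\,d\sigma(\omega)$. If $\varepsilon>0$ and $|\mathbb E_af|\le\varepsilon$ on $R$, then*
$$(\mathbb E_af-f_R)1_R\prec C(1+\|\sigma\|)\sqrt\varepsilon\;1_{\Lambda R}.$$

*Proof.* For a closed cube $T$ put
$$\Omega(T)=\{\omega:0<|E_\omega\cap T|<|T|\},\qquad n(T)=|\sigma|(\Omega(T)).$$
The set $\Omega(T)$ is measurable and increases with $T$. If $\omega\in\Omega(T)$, then $T$ meets $\partial E_\omega$.

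Let $\mathcal S=\mathcal F_a(R,\{T:n(T)\le\sqrt\varepsilon\})$ and $h=\sum_{S\in\mathcal S}f_S1_S$. Then $|h|\le\varepsilon$ and
$$(\mathbb E_af-f_R)1_R=(h-h_R)1_R+\sum_{S\in\mathcal S}(\mathbb E_af-f_S)1_S.\tag{4}$$

*The first term.* It vanishes if $\mathcal S=\{R\}$. Otherwise $n(K\hat S)>\sqrt\varepsilon$ for every $S\in\mathcal S$. Share the mass of each $S$ among the boundaries passing near it, by setting
$$h^\omega=\sum_{S:\ \omega\in\Omega(K\hat S)}\frac{f_S}{n(K\hat S)}1_S.$$
Then $h=\int h^\omega\,d|\sigma|$ and $|h^\omega|\le\sqrt\varepsilon$. Lemma 6 applies to $h^\omega/\sqrt\varepsilon$ with $\Sigma=KR\cap\partial E_\omega$. Integrating in $\omega$ gives
$$(h-h_R)1_R\prec C\|\sigma\|\sqrt\varepsilon\,1_{\Lambda R}.$$

*The remaining terms.* The term for $S$ vanishes if $\ell(S)=2^a$. Otherwise $n(KS)\le\sqrt\varepsilon$, and
$$(\mathbb E_af-f_S)1_S=\int_{\Omega(KS)}\big(\mathbb E_a1_{E_\omega}-(1_{E_\omega})_S\big)1_S\,d\sigma(\omega).$$
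For fixed $\omega$, consider the regular partition $\mathcal F_a(S,\{T:\omega\notin\Omega(T)\})$. The function $\mathbb E_a1_{E_\omega}$ is constant on each of its cubes $Q$, and $K\hat Q$ meets $KR\cap\partial E_\omega$ if $Q\ne S$. By Lemma 6, the integrand is $\prec C1_{\Lambda S}$.

Thus the term for $S$ is $\prec C\sqrt\varepsilon\,1_{\Lambda S}$. Summing over $S$ with (2) and substituting in (4) completes the proof. ∎

## 5. Rational subtori and the proof of Theorem A

Let $W$ be bounded and tame. First remove from $W$ its translates $W+y$, for the finitely many lexicographically positive $y$ with $(0,y)\in\Gamma$ and $|y|\le\operatorname{diam}W$. This preserves tameness and does not change $Y$. Each point of $Y$ now comes from exactly one point of $z+\Gamma$.

Constants in this section may depend on $\Gamma$ and $W$, but not on any scale or accuracy parameter.

A subspace $U\subset\mathbb R^{d+m}$ is *rational* if it is spanned by vectors of $\Gamma$. For such $U$, let $\lambda_U$ be the average of the counting measures of $z+u+\Gamma$, where $u$ is uniformly distributed in the torus $U/(U\cap\Gamma)$. The measure $\lambda_U$ is $U$-invariant and gives mass at most $C$ to each unit ball. Define a measure on $\mathbb R^d$ by
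$$\mu_U(E)=\lambda_U(E\times W).$$
Then $\mu=\mu_{\{0\}}$ is the counting measure of $Y$.

For $k\ge4$ and $j\ge1$, the model at scale $2^k$ and accuracy $2^{-j}$ is given by
$$U(k,j)=\operatorname{span}\{\gamma\in\Gamma:\ |p(\gamma)|\le2^{k-j},\ |q(\gamma)|\le2^{-j}\}.$$
This subspace increases with $k$. For fixed $k$ it equals $\{0\}$ for all large $j$. Put
$$\theta(U)=\max_{x\in\mathbb R^d,\ |x|=1}\operatorname{dist}((x,0),U).$$

**Lemma 8.** *For $U=U(k,j)$ we have*

*(a) $|\mathbb E_k\mu-\mathbb E_k\mu_U|\le C2^{-j}$;*

*(b) $\theta(U)\le C2^{(m+1)j-k}$.*

*Proof.* (a) Fix $Q\in\mathcal D_k$ and put $\mathcal N(\xi)=\#((\xi+\Gamma)\cap(Q\times W))$. Let $\gamma\ne0$ be one of the vectors defining $U$. We claim that
$$|\mathcal N(\xi+t\gamma)-\mathcal N(\xi)|\le C2^{-j}|Q|\qquad(\xi\in\mathbb R^{d+m},\ t\in\mathbb R).\tag{5}$$

Split $\xi+\Gamma$ into cosets $\zeta+\mathbb Z\gamma$. By (T1), the bounded set $\{s\in\mathbb R:\zeta+s\gamma\in Q\times W\}$ is a union of boundedly many intervals, possibly degenerate. So translation by $t\gamma$ changes the contribution of each coset by at most $C$.

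Only cosets whose line meets $Q\times W$ matter. Each such coset has at least $2^j$ points in $3Q\times W^+$, where $W^+$ is the closed $1$-neighbourhood of $W$. That set contains at most $C|Q|$ points of $\xi+\Gamma$. So at most $C2^{-j}|Q|$ cosets matter, which proves (5).

Choose a basis of $U$ among its defining vectors and apply (5) at most $d+m$ times. This gives $|\mathcal N(z+u)-\mathcal N(z)|\le C2^{-j}|Q|$ for all $u\in U$. Averaging over $u$ proves (a).

(b) Assume $\theta=\theta(U)>0$, and note that $\theta\le1$. Let $r$ be the covering radius of $\Gamma$. Choose $x$ with $|x|=3r/\theta$ and $\operatorname{dist}((x,0),U)=3r$. For each integer $n\ge0$, choose $\gamma_n\in\Gamma$ within distance $r$ of $(nx,0)$.

All the points $q(\gamma_n)$ lie in a ball of radius $r$. By the pigeonhole principle, there are $n'<n\le C2^{mj}$ such that $\gamma=\gamma_n-\gamma_{n'}$ satisfies $|q(\gamma)|\le2^{-j}$. We have $\operatorname{dist}(\gamma,U)\ge3r-2r>0$. So the definition of $U$ forces
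$$2^{k-j}<|p(\gamma)|\le C2^{mj}/\theta.\qquad∎$$

**Lemma 9.** *Let $U$ be rational, $R\in\mathcal D_b$ and $\theta(U)\le2^{-b-1}$. Then on $R$ the measure $\mu_U$ has a density of the form*
$$x\mapsto\int_{\mathbb R^m}1_W(\omega+Ax)\,d\sigma(\omega),$$
*where $A$ is linear and $\sigma$ is a positive measure with $\|\sigma\|\le C$.*

*Proof.* Write the orthogonal projection of $(x,0)$ onto $U$ as $(x+A_1x,A_2x)$. Then $\|A_1\|,\|A_2\|\le\theta(U)$. The graph of $A=A_2(I+A_1)^{-1}$ lies in $U$, and $\|A\|\le2^{-b}$.

In the coordinates $(x,\omega)=(x,y-Ax)$, the measure $\lambda_U$ is invariant under all translations in $x$. It therefore equals $dx\,d\sigma_0(\omega)$, where $\sigma_0$ gives mass at most $C$ to each unit ball. For $x\in R$, only $\omega\in W-AR$ contribute, and this set has diameter at most $C$. Take $\sigma$ to be the restriction of $\sigma_0$ to its closure. ∎

**Proof of Theorem A.** *The density.* Fix $J\ge1$. The increasing sequence $U(k,J)$ equals a fixed subspace $U_J$ for all $k\ge k_J$. By Lemma 8(b), $\theta(U_J)=0$. So $\mu_{U_J}$ is translation invariant, say $\mu_{U_J}=\rho_J\,dx$. Lemma 8(a) gives
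$$|\mathbb E_k\mu-\rho_J|\le C2^{-J}\qquad(k\ge k_J).$$
Since $J$ is arbitrary, $\mathbb E_k\mu$ converges uniformly to a constant $\rho$. Relative density of $Y$ gives $\rho>0$.

*The decomposition.* Put $\Delta_k=\mathbb E_k-\mathbb E_{k+1}$. Since $\Delta_k\mu_{U_J}=0$, for $n>k_J$ we have
$$\mathbb E_{k_J}\mu-\mathbb E_n\mu=\sum_{j\ge J}\ \sum_{k=k_J}^{n-1}\Delta_k\big(\mu_{U(k,j+1)}-\mu_{U(k,j)}\big).\tag{6}$$
Only finitely many terms are nonzero.

Fix $j$. As $k$ increases, each of $U(k,j)$ and $U(k,j+1)$ changes at most $d+m$ times. So the range of $k$ splits into at most $2(d+m)+1$ intervals $a\le k<b$ on which both subspaces are constant, say equal to $U$ and $U'$. Such an interval contributes $\mathbb E_a\nu-\mathbb E_b\nu$ to (6), where $\nu=\mu_{U'}-\mu_U$. Lemma 8(a) at scale $2^a$, followed by averaging, gives
$$|\mathbb E_k\nu|\le C2^{-j}\qquad(k\ge a).\tag{7}$$

*The cost of one interval.* By Lemma 8(b) with $k=b-1$, there is an integer constant $C_0$ such that
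$$\theta(U),\ \theta(U')\le2^{-(b-C_0j)-1}.$$
Put $b'=\max(a,b-C_0j)$. By (3) and (7),
$$\mathbb E_{b'}\nu-\mathbb E_b\nu\prec Cj2^{-j}.$$

If $b'>a$, apply Lemma 9 to $U$ and $U'$ on each $R\in\mathcal D_{b'}$. On $R$, the measure $\nu$ then has density $\int1_{E_\omega}\,d\sigma$, where $\sigma$ is a signed measure on two copies of $\mathbb R^m$, $\|\sigma\|\le C$, and each $E_\omega$ is an affine preimage of $W$. By (T2) and (7), Proposition 7 applies. Summing over $R$ gives
$$\mathbb E_a\nu-\mathbb E_{b'}\nu\prec C2^{-j/2}.$$
This also holds trivially if $b'=a$.

*Conclusion.* Summing over the intervals and over $j$ in (6), we obtain, uniformly in $n$,
$$\mathbb E_{k_J}\mu-\mathbb E_n\mu\prec C\sum_{j\ge J}\big(j2^{-j}+2^{-j/2}\big)\le C2^{-J/2}.\tag{8}$$
Take $J$ large and apply Corollary 3. ∎

**Remark.** Estimate (8) is additive in $\mu$, and $k_J$ may be increased freely. So Theorem A also holds for every Delone set that is a finite disjoint union of cut-and-project sets with tame windows, even if their lattices are unrelated. This includes the dense forests of [ASW, Theorem 1.2].

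## 6. Proof of Theorem B

We use the following theorem, due to Burago and Kleiner [BK1]; see [DKK, §4] for all $d\ge2$.

> For $d\ge2$ and $0<\alpha<\beta$, there is a continuous $f:[0,1]^d\to[\alpha,\beta]$ such that no bi-Lipschitz map $\Psi:[0,1]^d\to\mathbb R^d$ satisfies $|\det D\Psi|=f$ almost everywhere.

As in [BK1, H1], we plant one finite obstruction for each bi-Lipschitz constant. Put $I_n=\{1,\dots,n\}^d$.

**Lemma 10.** *Let $\mathcal L\subset\mathbb Z^d$ be a subgroup of finite index, let $P\subset\mathbb Z^d\setminus\mathcal L$ be a nonempty union of its cosets, and let $B\ge1$. There are $n$ and $S\subset\mathcal L\cap I_n$ such that no $X\subset\mathbb Z^d$ with $X\cap I_n=(P\cap I_n)\cup S$ admits a $B$-bi-Lipschitz bijection onto $\mathbb Z^d$.*

*Proof.* Let $\alpha$ and $\beta$ be the densities of $P$ and $P\cup\mathcal L$, and take $f$ as above. Choose $S_n\subset\mathcal L\cap I_n$ so that
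$$\nu_n=n^{-d}\sum_{x\in(P\cap I_n)\cup S_n}\delta_{x/n}\longrightarrow f\,dx\quad\text{weakly}.$$
To do this, cut $I_n$ into boxes of side about $\sqrt n$ and keep the appropriate proportion of $\mathcal L$ in each box.

If the lemma fails, then for each $n$ there are a set $X_n$ extending this pattern and a $B$-bi-Lipschitz bijection $F_n:X_n\to\mathbb Z^d$. Extend the map $x/n\mapsto F_n(x)/n$ to a $B$-Lipschitz map $\Psi_n$ of $\mathbb R^d$. After integer translations of the $F_n$, a subsequence converges locally uniformly to a map $\Psi$. Since $P/n$ becomes dense, $\Psi$ is $B$-bi-Lipschitz on $[0,1]^d$.

Suppose the ball of radius $r$ about $x_0$ lies in $(0,1)^d$. For large $n$ in the subsequence, the Lipschitz bound on $F_n^{-1}$ shows that every $w\in\mathbb Z^d$ with $|w/n-\Psi(x_0)|<r/(2B)$ has $F_n^{-1}(w)\in I_n$. So for every continuous $\zeta$ supported in the open ball of radius $r/(2B)$ about $\Psi(x_0)$,
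$$\int\zeta=\lim n^{-d}\sum_{w\in\mathbb Z^d}\zeta(w/n)=\lim\int\zeta\circ\Psi_n\,d\nu_n=\int_{[0,1]^d}(\zeta\circ\Psi)f.$$
By the area formula, $|\det D\Psi|=f$ almost everywhere near $x_0$. Since $x_0$ was arbitrary, this contradicts the choice of $f$. ∎

**Proof of Theorem B.** Let $\mathbb T^m=\mathbb R^m/\mathbb Z^m$. Let $\mathcal P_0$ be the set of $g\in C^\infty(\mathbb T^m)$ that equal $y_m$ in some neighbourhood of $0$, and let $\mathcal P$ be its closure in $C^\infty(\mathbb T^m)$.

Choose $g_*\in\mathcal P_0$ with regular value $0$, such that $\{g_*\le0\}$ is a smoothly embedded closed ball inside $(-\frac12,\frac12)^m$. Choose an open neighbourhood $\mathcal U$ of $g_*$ in $\mathcal P$ so small that for every $g\in\mathcal U$:

* $W_g=\{g\le0\}$ is again such a ball;
* $g<0$ on a fixed nonempty open set $O$.

Then $\mathcal M=\mathbb R^{m\times d}\times\mathcal U$ is a Baire space. For $(\Theta,g)\in\mathcal M$ put
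$$X(\Theta,g)=\{x\in\mathbb Z^d:g(\Theta x)\le0\}.$$
Let $\mathcal R_B$ be the set of pairs for which $X(\Theta,g)$ admits a $B$-bi-Lipschitz bijection onto $\mathbb Z^d$. We show that $\mathcal R_B$ is nowhere dense.

Let $\mathcal V\subset\mathcal M$ be nonempty and open. The condition that $\Theta\mathbb Z^d$ meets $O$ is open and dense in $\Theta$. So we can choose $(\Theta_0,g_0)\in\mathcal V$ such that $\Theta_0$ is rational, the finite group $G=\Theta_0\mathbb Z^d\subset\mathbb T^m$ meets $O$, and $g_0\in\mathcal P_0$. After a small perturbation away from $0$, we may also assume that $g_0$ has no zero on $G\setminus\{0\}$. Apply Lemma 10 to
$$\mathcal L=\{x\in\mathbb Z^d:\Theta_0x\in\mathbb Z^m\},\qquad P=\{x\in\mathbb Z^d:g_0(\Theta_0x)<0\},$$
obtaining $n$ and $S$.

Take $\xi\in\mathbb R^d$ with rationally independent coordinates, and set $\Theta_1x=\Theta_0x+\delta(\xi\cdot x)e_1$. For small $\delta>0$ we have $(\Theta_1,g_0)\in\mathcal V$, and:

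* for $x\in I_n\setminus\mathcal L$, the number $g_0(\Theta_1x)$ has the same nonzero sign as $g_0(\Theta_0x)$;
* for $x\in I_n\cap\mathcal L$, the points $\Theta_1x\in\mathbb T^m$ are distinct, nonzero, close to $0$ and on the $y_1$-axis. Since $m\ge2$, the function $g_0$ vanishes at them.

Add small multiples of bump functions at the latter points, with disjoint supports avoiding $0$ and all other points of $\Theta_1I_n$. This gives a pair $(\Theta_1,g_1)\in\mathcal V$ such that $g_1(\Theta_1x)$ is negative for $x\in(P\cap I_n)\cup S$ and positive for all other $x\in I_n$. These finitely many strict inequalities persist in a neighbourhood of $(\Theta_1,g_1)$. By Lemma 10, that neighbourhood misses $\mathcal R_B$. So $\mathcal R_B$ is nowhere dense.

The matrices $\Theta$ for which $\Theta\mathbb Z^d$ is not dense in $\mathbb T^m$ lie in countably many proper affine subspaces. By Baire's theorem, there is therefore a pair $(\Theta,g)$ outside all the sets $\mathcal R_B$, $B\in\mathbb N$, with $\Theta\mathbb Z^d$ dense. Define the lattice
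$$\Gamma=\{(x+Ty,\,y):\ x\in\mathbb Z^d,\ y\in\Theta x+\mathbb Z^m\}.$$
Here the linear map $T:\mathbb R^m\to\mathbb R^d$ is chosen outside countably many proper affine subspaces, so that $p|_\Gamma$ is injective.

The group $q(\Gamma)$ is dense, so the cut-and-project set $Y$ with $z=0$ and window $W_g$ is a Delone set. Each $x\in X(\Theta,g)$ determines a unique $y\in W_g\cap(\Theta x+\mathbb Z^m)$. The map $x\mapsto x+Ty$ is a bounded-displacement bijection from $X(\Theta,g)$ onto $Y$, and hence is bi-Lipschitz. Therefore $Y$ is not rectifiable. ∎
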